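\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sN}{\mathsf N}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Lat}{\operatorname{Lat}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[Cluster relations from sheaves on threefolds]{Cluster relations and affine $T$-systems from sheaves on local Calabi--Yau threefolds}
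\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To a torsion-free sheaf on a crepant resolution of a threefold singularity we attach a tau function, which counts its modifications along the exceptional fiber. For a line bundle this is the discrete Fourier transform of the Donaldson--Thomas series, defined with Euler characteristics. We prove that these tau functions obey the multiplication rule of a cluster character, in every rank and with no toric assumption. When there is a tilting bundle, they parametrize the general seed of the associated cluster algebra, and they satisfy a Laurent property. As an application we give the general solution of the $T$-system whose boundary conditions are coded by any pair of simply laced affine Dynkin diagrams.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Boundary conditions, networks and partition functions}

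The behavior of the octahedron recurrence, or $T$-system, is governed by the boundary conditions in its two space directions. Di Francesco and Kedem \cite{DFK} solved it by paths on planar networks in the presence of walls. Their formulas account for Laurent positivity and for Zamolodchikov periodicity in type $A_r\times A_\ell$. They also considered boundaries coded by affine Dynkin diagrams of type $A$, which place the system on a torus and lead to the pentagram maps. For two finite Dynkin diagrams of any type the system is periodic \cite{Keller}. For two affine diagrams it is not (see \cite{GP} for this class of systems), and one wants instead a general solution in coordinates where the evolution is linear.

On a torus, with autonomous coefficients, such coordinates come from the spectral curve of a dimer model \cite{GK,Fock}. For general coefficients, Bershtein, Gavrylenko and Marshakov \cite{BGM1,BGM2} conjectured that the solution is a Fourier transform of the topological string partition function of a toric Calabi--Yau threefold. Cases of Painlev\'e type were proved in \cite{JNS,BS,Shch}, and a dimer interpretation was proposed in \cite{Sem}. The closely related KP integrability of toric partition functions is studied in \cite{WYZ}. Bonelli, Del Monte and Tanzini \cite{BDT} placed the correspondence in the wider setting of the quivers of five-dimensional superconformal theories, which arise from threefold singularities.

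The proofs just cited depend on instanton counting or on toric geometry. Most threefold singularities are not toric, and most of their cluster variables correspond to sheaves of higher rank. This already happens for $T$-systems with a factor of type $\tilde D$ or $\tilde E$.

In this paper we establish a correspondence between sheaf counting and cluster algebras for \emph{every} projective crepant resolution of a threefold singularity, and for sheaves of every rank. The part of a network is played by the threefold. A boundary condition is a sheaf on the complement of the exceptional fiber, and the configurations to be counted are its extensions across that fiber. The exchange relation is then a consequence of Serre duality.

Two ideas in the proof come from elsewhere. The first is that duality forces exactly one of two extension classes to lift. It underlies the multiplication formulas for cluster characters of Caldero--Keller, Geiss--Leclerc--Schr\"oer and Palu \cite{CK,GLS,Palu}, and it is the analogue of graphical condensation \cite{Kuo,Speyer}. The second is to read off a Poisson bracket from Euler characteristics of projectivized spaces of extensions, as in \cite{JS}. Cluster transformations were related to Donaldson--Thomas theory for modules over a quiver with potential in \cite{Nagao,Bri}. Our series count coherent sheaves on the resolution itself, and contain a two-sided sum over compact divisors.

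\subsection{Definitions}

\subsubsection{$T$-systems with affine boundaries}

Let $V,V'$ be two-dimensional complex vector spaces and $G\subset SL(V)\times SL(V')$ a finite subgroup. For irreducible representations $\rho,\rho'$ of $G$, let $A_{\rho\rho'}$ and $A'_{\rho\rho'}$ be the multiplicities of $\rho'$ in $\rho\otimes V$ and in $\rho\otimes V'$. The matrices $A,A'$ are symmetric and commute. If $\epsilon=(-1,-1)$ lies in $G$, call a pair $(\rho,n)$, $n\in\Z$, \emph{even} when $\rho(\epsilon)=(-1)^n$. Otherwise call all pairs even.

The \emph{$T$-system of $G$} has one unknown $T_\rho(n)$ for each even pair, and reads
\begin{equation}\label{tsys}
T_\rho(n+1)T_\rho(n-1)=\prod_{\rho'}T_{\rho'}(n)^{A_{\rho\rho'}}+c_\rho(n)\prod_{\rho'}T_{\rho'}(n)^{A'_{\rho\rho'}} .
\end{equation}
The coefficients are required to satisfy
\begin{equation}\label{coef}
c_\rho(n+1)c_\rho(n-1)=\prod_{\rho'}c_{\rho'}(n)^{A_{\rho\rho'}} .
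\end{equation}
The ratios $Y_\rho(n)=c_\rho(n)\prod_{\rho'}T_{\rho'}(n)^{A'_{\rho\rho'}-A_{\rho\rho'}}$ then obey the $Y$-system
\begin{equation}\label{ysys}
Y_\rho(n+1)Y_\rho(n-1)=\prod_{\rho'}\frac{(1+Y_{\rho'}(n))^{A'_{\rho\rho'}}}{(1+Y_{\rho'}(n)^{-1})^{A_{\rho\rho'}}} .
\end{equation}
Its initial data are the $Y_\rho(0)$ and $Y_\rho(1)$. We call a solution \emph{general} if these are algebraically independent.

By the McKay correspondence, the groups $G=\Gamma\times\Gamma'$ give all pairs of simply laced affine Dynkin diagrams. Two cyclic groups give the torus $(\tilde A_{r-1},\tilde A_{\ell-1})$ of \cite[Sect.~6.1]{DFK}.

\subsubsection{Lattices and tau functions}\label{defsec}

Let $X_0$ be a smooth complex threefold with trivial canonical bundle, with a projective birational morphism to a normal affine variety. Let $(R,\fm)$ be the complete local ring of a point of this variety, and $X$ the base change of $X_0$ to $R$. Let $Z\subset X$ be the closed fiber, $I=\fm\cO_X$, and $j:U=X\setminus Z\to X$ the inclusion. The letters $M,N,B$ denote torsion-free coherent sheaves on $X$. We abbreviate $j_*j^*M$ to $j_*M$, and write $\Ext_U$ for extensions between restrictions to $U$.

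A \emph{lattice} in $M$ is a coherent subsheaf $E\subset j_*M$ with $E|_U=M|_U$. Let $\sN$ be the Grothendieck group of coherent sheaves supported on $Z$, modulo the classes $\alpha$ such that $\chi(P,\alpha)=0$ for all vector bundles $P$. Here $\chi$ is the Euler form. The \emph{class} of a lattice is
\[
[M:E]=[M/(M\cap E)]-[E/(M\cap E)]\in\sN .
\]
We show in Sect.~\ref{latsec} that the lattices of class $\alpha$ form a projective scheme $\Lat_\alpha(M)$. Writing $e$ for the topological Euler characteristic, we define
\begin{equation}\label{taudef}
\tau(M)=\sum_{\alpha\in\sN}e\big(\Lat_\alpha(M)\big)\,x^\alpha .
\end{equation}
This is a nonzero element of a field of formal series, which has the Poisson bracket $\{x^\alpha,x^\beta\}=\chi(\alpha,\beta)x^{\alpha+\beta}$. Up to a monomial, $\tau(M)$ depends only on $M|_U$. For a line bundle it is a Fourier transform of the Donaldson--Thomas series, see \eqref{rankone}.

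A class $\xi\in\Ext^1_U(M,N)$ is represented by an exact sequence
\begin{equation}\label{ses}
0\to N|_U\to B|_U\to M|_U\to0
\end{equation}
for some $B$. A lattice $G$ in $B$ has two \emph{pieces}: its image $E$ in $j_*M$, and $F=G\cap j_*N$. By the snake lemma the class
\[
c=[M:E]+[N:F]-[B:G]
\]
does not depend on $G$. The series $\tau_\xi=x^c\,\tau(B)$ does not depend on the choice of $B$, nor on the scale of $\xi$. If \eqref{ses} is the restriction of a complex $N\to B\to M$ on $X$, then $c$ is the class of that complex, with $M$ in degree $0$.

\subsection{Main results}

\begin{thm}\label{main}
For all torsion-free sheaves $M,N$ on $X$ we have $\tau(M\oplus N)=\tau(M)\tau(N)$. If $\Ext^1_U(M,N)$ and $\Ext^1_U(N,M)$ are finite-dimensional, then they have the same dimension $d$, and
\[
d\,\tau(M)\tau(N)=\int_{\PP\Ext^1_U(M,N)}\tau_\xi\,de+\int_{\PP\Ext^1_U(N,M)}\tau_\eta\,de .
\]
In particular, if $d=1$ and $B,B'$ are the middle terms of the two non-split extensions, then
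\begin{equation}\label{exch}
\tau(M)\tau(N)=x^{c}\,\tau(B)+x^{c'}\,\tau(B').
\end{equation}
\end{thm}

The integrals are taken coefficient by coefficient with respect to the Euler characteristic. When the singularity is isolated, the finiteness hypothesis holds for all vector bundles.

Initial data are supplied by a tilting bundle $T=T_1\oplus\dots\oplus T_r$ on $X$, with indecomposable and pairwise non-isomorphic summands. Let $S_1,\dots,S_r\in D^b(X)$ correspond to the simple $\End(T)$-modules. The numbers $b_{jk}=\dim\Ext^1(S_j,S_k)$ define the quiver of $T$. Put
\[
Y_k=x^{[S_k]}\prod_j\tau(T_j)^{b_{kj}-b_{jk}} .
\]
The group $\sN$ then has rank $r$, so these are $r$ series in $r$ variables.

\begin{thm}\label{seed}
The series $Y_1,\dots,Y_r$ are algebraically independent, and
\[
\{Y_j,Y_k\}=(b_{kj}-b_{jk})\,Y_jY_k .
\]
For each $k$ there are a torsion-free sheaf $T_k^*$ and a class $c$ such that
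\[
\tau(T_k)\,\tau(T_k^*)=x^c\Big(\prod_j\tau(T_j)^{b_{jk}}+x^{[S_k]}\prod_j\tau(T_j)^{b_{kj}}\Big).
\]
\end{thm}

The next theorem applies to sheaves that need not be rigid, nor obtained from $T$ by mutations.

\begin{thm}\label{laurent}
Let $N$ be a torsion-free sheaf such that $d_i=\dim\Ext^1_U(T_i,N)$ is finite for all $i$. Then $\tau(N)$ is a Laurent polynomial in $\tau(T_1),\dots,\tau(T_r)$ with coefficients in $\Z[\sN]$. More precisely, it is a Laurent monomial times a polynomial in $Y_1,\dots,Y_r$ with integer coefficients, of degree at most $d_i$ in $Y_i$.
\end{thm}

Finally we return to the $T$-system.

\begin{thm}\label{affine}
For each finite subgroup $G\subset SL(V)\times SL(V')$ there are a threefold $X$ as above and vector bundles $M_\rho(n)$ on $X$, of rank $\dim\rho$, with the following properties.
\begin{enumerate}
\item The series $T_\rho(n)=\tau(M_\rho(n))$ solve \eqref{tsys}, with monomial coefficients $c_\rho(n)$ satisfying \eqref{coef}.
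\item The corresponding solution of \eqref{ysys} is general.
\item The evolution is linear: there is a line bundle $L$ such that $T_\rho(n+|G|)$ is obtained from $T_\rho(n)$ by the substitution $x^\alpha\mapsto x^{\alpha\otimes L}$.
\end{enumerate}
\end{thm}

The threefold is a crepant resolution of the quotient of the conifold by $G$. All our series are formal, and use Euler characteristics without the Behrend weight. We comment on this in Sect.~\ref{limits}.

\subsection{Outline}

In Sect.~\ref{latsec} we show that $\tau(M)$ is well defined, and compute it in rank one. Sect.~\ref{bilsec} contains the proof of Theorem \ref{main} and of a companion identity for the Poisson bracket. This identity gives Theorems \ref{seed} and \ref{laurent} in Sect.~\ref{tiltsec}. Theorem \ref{affine} is proved in Sect.~\ref{affsec}. In Sect.~\ref{othersec} we treat other boundary conditions, including the toric ones of \cite{BGM1,BGM2}.

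\section{Lattices and their partition functions}\label{latsec}

\subsection{Duality}

For coherent sheaves $E,F$ on $X$, the groups $\Ext^i(E,F)$ are finitely generated $R$-modules. They fit into the sequence of local cohomology
\begin{equation}\label{les}
\cdots\to\Ext^i_Z(E,F)\to\Ext^i(E,F)\to\Ext^i_U(E,F)\xrightarrow{\ \delta\ }\Ext^{i+1}_Z(E,F)\to\cdots
\end{equation}
We combine Grothendieck duality for $X\to\operatorname{Spec}R$ with local duality on $R$ \cite{Har}. As $\omega_X\simeq\cO_X$, this gives:
\begin{equation}\label{dual}
\Ext^i_Z(E,F)\ \text{ is the Matlis dual of }\ \Ext^{3-i}(F,E).
\end{equation}
The pairing is composition, followed by the trace and by a residue map $\operatorname{res}:H^3_Z(X,\cO_X)\to\C$. An element of the first group is therefore zero if it pairs to zero with the second. If one of the two groups is finite-dimensional, the other has the same dimension.

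Two consequences will be used often. We have $\chi(\alpha,E)=-\chi(E,\alpha)$ for $\alpha\in\sN$. We also have $\Ext^3(E,F)=0$ when $E$ is torsion-free.

\subsection{Lattices in an extension}

For lattices $E$ in $M$ and $F$ in $N$, let
\[
\Lambda(E,F)=\operatorname{Im}\big(\Ext^1(E,F)\to\Ext^1_U(M,N)\big).
\]
This space can only grow when $E$ is made smaller or $F$ larger.

\begin{lemma}\label{fiber}
The space $\Hom(E,j_*N/F)=\Ext^1_Z(E,F)$ has finite dimension, which we denote by $a(E,F)$. For the extension \eqref{ses}, lattices in $B$ with pieces $(E,F)$ exist if and only if $\xi\in\Lambda(E,F)$. They then form an affine space over $\Hom(E,j_*N/F)$.
\end{lemma}

\begin{proof}
The local cohomology sheaves of $F$ along $Z$ are $0$ in degree zero and $j_*N/F$ in degree one. This gives the equality of the two spaces. The $R$-module $\Hom_U(M,N)$ is finitely generated, because it embeds in the double dual of $\Hom(E,F)$. By \eqref{les}, $\Ext^1_Z(E,F)$ is finitely generated. It is also $\fm$-torsion, hence finite-dimensional.

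If $G$ has pieces $(E,F)$, then $G/F\subset j_*B/F$ maps isomorphically onto $E$. Such lattices are thus the same as lifts of the inclusion $E\subset j_*M$ to a map $E\to j_*B/F$. Two lifts differ by a map $E\to j_*N/F$.

If $G$ exists, the extension $0\to F\to G\to E\to0$ restricts to $\xi$. Conversely, an extension of $E$ by $F$ that restricts to $\xi$ is torsion-free. It therefore embeds in $j_*B$ as a lattice with pieces $(E,F)$.
\end{proof}

\subsection{Boundedness}

Fix a relatively ample line bundle $H$. For $\alpha\in\sN$ write
\[
\chi(\alpha\otimes H^k)=h_2(\alpha)k^2+h_1(\alpha)k+h_0(\alpha),
\]
so that $h_1\in\frac12\Z$ and $h_0\in\Z$. For a lattice $E$ in $M$ we put $h_i(E)=h_i([M:E])$.

\begin{prop}\label{bounded}
The function $h_1$ is bounded below on the lattices in $M$. For any real $u,v$, the lattices with $h_1\le u$ and $h_0\le v$ have finitely many classes, and they all lie between two fixed lattices $E^-\subset E^+$.
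\end{prop}

\begin{proof}
We use induction on the rank. The statement does not change when $M$ is replaced by a lattice in $M$.

\emph{Rank one.} We may take $M=L\otimes J$, where $L$ is a line bundle and $J$ is the ideal of the closure of a subscheme of $U$ of codimension at least two. The double dual of a lattice $E$ is $L(-D)$, with $D$ a divisor supported on $Z$. Then $E\subset L(-D)\otimes J$, and the quotient $K$ is supported on $Z$ and has dimension at most one. The zero locus of $J$ meets $Z$ in finitely many points, so Riemann--Roch gives
\[
h_1(E)=L\cdot D\cdot H-\tfrac12D^2\cdot H+\deg_HK .
\]
The form $D^2\cdot H$ is negative definite on divisors supported on $Z$. To see this, restrict to a general surface in a multiple of $H$ and apply \cite[Lemma 3.40]{KM}. Hence $h_1$ is bounded below. Moreover $h_1\le u$ leaves finitely many $D$ and bounds $\deg_HK$.

Fix $D$, and let $K_0\subset K$ be the largest zero-dimensional subsheaf. The sheaf $K/K_0$ is pure of bounded degree, so it is killed by a fixed power of $I$. It is thus a pure quotient of a fixed sheaf on a projective scheme. By Grothendieck's lemma \cite[Lemma 1.7.9]{HL}, $\chi(K/K_0)$ is bounded below. The condition $h_0\le v$ now bounds the length of $K_0$. So $K$ is killed by a fixed power of $I$ and has finitely many Hilbert polynomials. Since Quot schemes are of finite type, it has finitely many classes.

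\emph{Higher rank.} Place a sheaf $B$ of rank at least two in a sequence \eqref{ses}, with $M,N$ of smaller rank. The class of a lattice $G$ is the sum of the classes of its pieces $(E,F)$, up to a constant. Thus $h_1$ is bounded below.

Suppose $h_1(G)\le u$ and $h_0(G)\le v$. Then $h_1(E)$ and $h_1(F)$ are bounded above. By induction $h_0(E)$ and $h_0(F)$ are bounded below, and so they are also bounded above. Hence finitely many classes occur, and
\[
E^-\subset E\subset E^+,\qquad F^-\subset F\subset F^+
\]
for fixed lattices $E^\pm,F^\pm$.

Let $G'\subset G$ be the preimage of $E^-$. The lattice $G'+F^+$ has pieces $(E^-,F^+)$. By Lemma \ref{fiber}, the lattices with these pieces differ by elements of a finite-dimensional space of maps $E^-\to j_*N/F^+$. The images of these maps lie in $F^{++}/F^+$ for one lattice $F^{++}$. Hence $G^1=G'+F^{++}$ does not depend on $G$. Choose $k$ with $I^kE^+\subset E^-$ and $I^kF^{++}\subset F^-$. Then $I^kG\subset G^1$ and $I^kG^1\subset G$. So $G$ lies between the lattices $I^kG^1$ and $\mathcal Hom(I^k,G^1)$.
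\end{proof}

It follows that $\Lat_\alpha(M)$ is a union of connected components of a Quot scheme of $E^+/E^-$, with fixed Hilbert polynomial. It is therefore projective.

The group $\sN$ is torsion-free. Choose a total group order on it that refines the lexicographic order on $(h_1,h_0)$. Let $\mathbb F$ be the field of series $\sum f_\alpha x^\alpha$ with rational coefficients and well-ordered support. By Proposition \ref{bounded} the classes of lattices in $M$ form a well-ordered set, so $\tau(M)\in\mathbb F$. The \emph{leading term} of a series is its term of least exponent.

\begin{lemma}\label{leading}
The leading coefficient of $\tau(M)$ is $1$.
\end{lemma}

\begin{proof}
Let $\mu$ be the least class of a lattice, and let $E,E'$ have class $\mu$. The classes of $E\cap E'$ and $E+E'$ add up to $2\mu$, so both equal $\mu$. The quotient $(E+E')/(E\cap E')$ then has zero Hilbert polynomial, whence $E=E'$.
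\end{proof}

\begin{prop}\label{count}
For $\xi\in\Ext^1_U(M,N)$, the set
\[
\Sigma^\xi_{\alpha\beta}=\{(E,F)\in\Lat_\alpha(M)\times\Lat_\beta(N):\ \xi\in\Lambda(E,F)\}
\]
is constructible, and $\tau_\xi=\sum_{\alpha,\beta}e(\Sigma^\xi_{\alpha\beta})\,x^{\alpha+\beta}$. In particular $\tau(M\oplus N)=\tau(M)\tau(N)$.
\end{prop}

\begin{proof}
The pieces of $G\in\Lat_\gamma(B)$ vary in flat families over the strata of a finite stratification. So $G\mapsto(E,F)$ is a constructible map. By Lemma \ref{fiber}, its image is the union of the $\Sigma^\xi_{\alpha\beta}$ with $\alpha+\beta=\gamma+c$. Each fiber is the image of an affine space under an injective morphism, and has Euler characteristic $1$. The last statement is the case $\xi=0$.
\end{proof}

\subsection{The rank one case}

By Riemann--Roch, a class $\alpha\in\sN$ is determined by the divisor $\ch_1(\alpha)$, the curve class $\ch_2(\alpha)$ and $\chi(\alpha)$. Write $x^\alpha=s^{\ch_1}Q^{\ch_2}q^{\chi}$. Let $\operatorname{Hilb}_{\beta,n}$ parametrize the subschemes $C$ of dimension at most one supported on $Z$, with $[C]=\beta$ and $\chi(\cO_C)=n$. The series
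\[
\cZ(Q,q)=\sum_{\beta,n}e(\operatorname{Hilb}_{\beta,n})\,Q^\beta q^n
\]
is the Euler characteristic version of the Donaldson--Thomas series \cite{Toda,ST}. The lattices in a line bundle $L$ are the sheaves $L(-D)\otimes I_C$. Hence
\begin{equation}\label{rankone}
\tau(L)=\sum_Ds^D\,Q^{LD-\frac12D^2}\,q^{\frac16D^3-\frac12LD^2+\frac12L^2D+\frac1{12}c_2D}\ \cZ\big(q^{L-D}Q,\,q\big).
\end{equation}
The sum runs over all divisors $D$ supported on $Z$, and $q^{L-D}Q$ denotes the substitution $Q^\beta\mapsto q^{(L-D)\cdot\beta}Q^\beta$.

\section{Bilinear relations}\label{bilsec}

\subsection{Which extensions lift}

\begin{lemma}\label{dichotomy}
If $\Ext^1_U(M,N)$ and $\Ext^1_U(N,M)$ are finite-dimensional, they have the same dimension $d$. For all lattices $E$ in $M$ and $F$ in $N$,
\[
\dim\Lambda(E,F)+\dim\Lambda(F,E)=d .
\]
\end{lemma}

\begin{proof}
For $\xi\in\Ext^1_U(M,N)$ and $\eta\in\Ext^1_U(N,M)$, put
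\[
\langle\xi,\eta\rangle=\operatorname{res}\,\delta\big(\operatorname{tr}(\eta\xi)\big),
\]
where $\delta:H^2(U,\cO)\to H^3_Z(X,\cO)$. No lattice enters this definition.

The map $\delta$ commutes, up to sign, with composition by classes defined on $X$. So if $\eta$ is the restriction of $\tilde\eta\in\Ext^1(F,E)$, then $\pm\langle\xi,\eta\rangle$ is the pairing \eqref{dual} of $\delta\xi\in\Ext^2_Z(E,F)$ with $\tilde\eta$. By \eqref{les}, $\xi\in\Lambda(E,F)$ if and only if $\delta\xi=0$. Therefore
\begin{equation}\label{perp}
\Lambda(E,F)=\{\xi:\ \langle\xi,\Lambda(F,E)\rangle=0\}.
\end{equation}

It remains to show that the pairing is perfect. Some power $\fm^l$ kills $\Ext^1_U(M,N)$. The module $\bigoplus_k\Ext^1(E,I^kF)$ is finitely generated over $\bigoplus_k\fm^k$, by \cite[3.3.2]{EGA} and a locally free resolution of $E$. Hence for large $k$ the image of $\Ext^1(E,I^kF)$ in $\Ext^1(E,F)$ lies in $\fm^l\Ext^1(E,F)$. For such $k$ we have $\Lambda(E,I^kF)=0$.

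By \eqref{perp}, applied to $(E,I^kF)$, no nonzero $\xi$ is orthogonal to all $\eta$. The same argument with $M$ and $N$ exchanged shows that the two dimensions agree. So the pairing is perfect, and \eqref{perp} gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a function $g$ on pairs of lattices, constructible on each $\Lat_\alpha(M)\times\Lat_\beta(N)$, write
\[
\langle\!\langle g\rangle\!\rangle=\sum_{\alpha,\beta}x^{\alpha+\beta}\int_{\Lat_\alpha(M)\times\Lat_\beta(N)}g(E,F)\,de .
\]
Thus $\langle\!\langle1\rangle\!\rangle=\tau(M)\tau(N)$.

\begin{lemma}\label{fubini}
If $\mathbb V=\Ext^1_U(M,N)$ is finite-dimensional, the coefficients of $\tau_\xi$ are constructible functions on $\PP\mathbb V$, and
\[
\int_{\PP\mathbb V}\tau_\xi\,de=\langle\!\langle\dim\Lambda(E,F)\rangle\!\rangle .
\]
\end{lemma}

\begin{proof}
Fix $\alpha,\beta$. We show that the set of triples $(E,F,[\xi])$ with $\xi\in\Lambda(E,F)$ is constructible. The lemma then follows from Proposition \ref{count}, by computing the Euler characteristic of this set through its two projections.

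Let $\upsilon\in\Ext^1_U(M\otimes\mathbb V,N)$ be the universal class. Choose a lattice $F^-$ contained in all $F\in\Lat_\beta(N)$. Take a lattice $G$ in the middle term of $\upsilon$. By the Artin--Rees lemma, the second piece of $I^kG$ lies in $F^-$ for large $k$. Its first piece contains $E^-\otimes\mathbb V$ for some lattice $E^-$, which we may take inside all $E\in\Lat_\alpha(M)$. Then $\Lambda(E^-,F)=\mathbb V$ for all $F\in\Lat_\beta(N)$.

The lattice $\tilde E=E\otimes\xi+E^-\otimes\mathbb V$ in $M\otimes\mathbb V$ depends algebraically on $(E,[\xi])$. It is the direct sum of $E\otimes\xi$ and of $E^-\otimes\mathbb V'$, for any complement $\mathbb V'$ to $\C\xi$. So $\xi\in\Lambda(E,F)$ if and only if $\upsilon\in\Lambda(\tilde E,F)$. This condition is constructible by Proposition \ref{count}.
\end{proof}

The first statement of Theorem \ref{main} is in Proposition \ref{count}. For the second, apply $\langle\!\langle\cdot\rangle\!\rangle$ to the identity of Lemma \ref{dichotomy}, and use Lemma \ref{fubini} on both terms. \qed

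\subsection{The Poisson bracket of two tau functions}

For $u\in K_0(X)$, let $\partial_u$ be the derivation of $\mathbb F$ defined termwise by $\partial_ux^\alpha=\chi(u,\alpha)x^\alpha$.

Assume that $\Ext^1_U(M,N)$ is finite-dimensional. For lattices $E,F$ put
\[
\kappa(E,F)=-\dim\frac{\Hom_U(M,N)}{\Hom(E,F)}-\dim\Ext^1(E,F)+\dim\Ext^2(E,F).
\]
All three terms are finite, by \eqref{les}, \eqref{dual} and Lemma \ref{fiber}. This is a regularized Euler form. Indeed, for $F\subset F'$ and $E\subset E'$ the long exact sequences of $\Ext$ give
\[
\kappa(E,F')-\kappa(E,F)=\chi(E,F'/F),\qquad \kappa(E',F)-\kappa(E,F)=\chi(E'/E,F).
\]
Hence, if $E$ and $F$ have classes $\alpha$ and $\beta$,
\begin{equation}\label{kappa}
\kappa(E,F)=\kappa(M,N)-\chi(M,\beta)+\chi(N,\alpha)+\chi(\alpha,\beta).
\end{equation}

\begin{prop}\label{poisson}
If $\Ext^1_U(M,N)$ is finite-dimensional, then
\begin{multline*}
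\tau(M)\,\partial_M\tau(N)-\tau(N)\,\partial_N\tau(M)-\{\tau(M),\tau(N)\}-\kappa(M,N)\,\tau(M)\tau(N)\\
=\int_{\PP\Ext^1_U(M,N)}\tau_\xi\,de .
\end{multline*}
\end{prop}

\begin{proof}
Let $\C^*$ act on $\Lat_\gamma(M\oplus N)$ by scaling $N$. The fixed points are the lattices $E\oplus F$. The complement of the fixed locus has a finite stratification whose strata admit geometric quotients, so its orbit space has an Euler characteristic.

Take pieces with respect to the sequence $N\to M\oplus N\to M$. By Lemma \ref{fiber}, this maps the orbit space to the pairs $(E,F)$, with fibers $\PP\Hom(E,j_*N/F)$. The opposite sequence $M\to M\oplus N\to N$ gives a second map, with fibers $\PP\Hom(F,j_*M/E)$. Computing the Euler characteristic in these two ways, we get
\begin{equation}\label{twoways}
\langle\!\langle a(F,E)-a(E,F)\rangle\!\rangle=0 .
\end{equation}

By \eqref{dual}, $a(F,E)=\dim\Ext^2(E,F)$. By \eqref{les},
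\[
a(E,F)=\dim\frac{\Hom_U(M,N)}{\Hom(E,F)}+\dim\Ext^1(E,F)-\dim\Lambda(E,F).
\]
So $a(F,E)-a(E,F)=\kappa(E,F)+\dim\Lambda(E,F)$. Substitute this in \eqref{twoways}, and use \eqref{kappa} and Lemma \ref{fubini}.
\end{proof}

\section{Tilting bundles as initial data}\label{tiltsec}

Let $T=\bigoplus T_j$ be a tilting bundle as in Theorem \ref{seed}. Thus $\Ext^{>0}(T,T)=0$, and $R\Hom(T,-)$ identifies $D^b(X)$ with the bounded derived category of finitely generated $\End(T)$-modules. The classes $[T_j]$ are a basis of $K_0(X)$, the classes $[S_k]$ are a basis of the Grothendieck group of sheaves supported on $Z$, and $\chi(T_j,S_k)=\delta_{jk}$. The latter group is therefore $\sN$, and there is a natural map $\sN\to K_0(X)$.

By \eqref{dual}, $\Ext^i_Z(T,T)=0$ for $i\le2$. It follows that
\begin{equation}\label{rigid}
\Hom_U(T,T)=\Hom(T,T),\qquad \Ext^1_U(T,T)=0,\qquad \kappa(T_i,T_j)=0 .
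\end{equation}

Write $\tau_j=\tau(T_j)$ and $\partial_j=\partial_{T_j}$. For $u=\sum n_j[T_j]$, put $\tau^u=\prod\tau_j^{n_j}$. For $\sigma\in\sN$, put $Y^\sigma=x^\sigma/\tau^\sigma$. We will use the derivations
\[
D_i=\partial_i-\tau_i^{-1}\{\tau_i,\ \cdot\ \} .
\]

\subsection{The general seed: proof of Theorem \ref{seed}}

By Serre duality, the minimal projective resolution of the $k$-th simple module corresponds to a complex of bundles
\begin{equation}\label{resol}
T_k\to B\to B'\to T_k,\qquad B=\bigoplus_jT_j^{\oplus b_{jk}},\quad B'=\bigoplus_jT_j^{\oplus b_{kj}},
\end{equation}
which represents $S_k$. In particular $[S_k]=[B]-[B']$ in $K_0(X)$, so that $Y_k=Y^{[S_k]}$.

Proposition \ref{poisson} for the pair $(T_i,T_j)$, together with \eqref{rigid}, gives $D_i\tau_j/\tau_j=\partial_j\tau_i/\tau_i$. Hence
\begin{equation}\label{Dtau}
D_i\tau^u/\tau^u=\partial_u\tau_i/\tau_i\qquad(u\in K_0(X)).
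\end{equation}
Since $\{x^\sigma,f\}=x^\sigma\partial_\sigma f$, we also have $D_ix^\sigma/x^\sigma=\chi(T_i,\sigma)+\partial_\sigma\tau_i/\tau_i$. Subtracting,
\begin{equation}\label{eigen}
D_iY^\sigma=\chi(T_i,\sigma)\,Y^\sigma .
\end{equation}
The monomials in $Y_1,\dots,Y_r$ are thus joint eigenvectors of the $D_i$ with distinct eigenvalues. They are linearly independent, so the $Y_k$ are algebraically independent.

If $\sigma$ maps to $\sum n_j[T_j]$, then $\{Y^\sigma,f\}=Y^\sigma\sum n_jD_jf$. By \eqref{eigen},
\[
\{Y^\sigma,Y^{\sigma'}\}=\chi(\sigma,\sigma')\,Y^\sigma Y^{\sigma'} .
\]
This is the stated bracket, because $\chi(S_j,S_k)=b_{kj}-b_{jk}$.

For the exchange relation, let $T_k^*$ be the kernel of $B'\to T_k$. The complex \eqref{resol} is exact on $U$, where it splits into two short exact sequences
\[
0\to T_k\to B\to T_k^*\to0,\qquad 0\to T_k^*\to B'\to T_k\to0 .
\]
By \eqref{rigid} and Serre duality,
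\begin{align*}
\Ext^1_U(T_k,T_k^*)&=\operatorname{coker}\big(\Hom(T_k,B')\to\End T_k\big)=\Hom(T_k,S_k)=\C,\\
\Ext^1_U(T_k^*,T_k)&=\operatorname{coker}\big(\Hom(B,T_k)\to\End T_k\big)=\Ext^3(S_k,T_k)=\C .
\end{align*}
Each cokernel is spanned by the identity of $T_k$, so both sequences are non-split. Now apply \eqref{exch}. The two exponents $c,c'$ differ by the class of \eqref{resol}, which is $[S_k]$. \qed

\subsection{The Laurent property: proof of Theorem \ref{laurent}}

Put $f(N)=\tau(N)/\tau^{[N]}$ and $\kappa_i(N)=\kappa(T_i,N)$. We first show that $f(N)$ satisfies a linear differential equation with constant coefficients.

\begin{lemma}\label{ode}
If $d=\dim\Ext^1_U(T_i,N)$ is finite, then
\[
\prod_{m=0}^{d}\big(D_i-\kappa_i(N)-m\big)\,f(N)=0 .
\]
\end{lemma}

\begin{proof}
For $\xi\in\Ext^1_U(T_i,N)$, let $B$ be a middle term, and write $\tau_\xi=x^c\tau(B)$. In $K_0(X)$ we have $c=[T_i]+[N]-[B]$. Hence
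\[
g_\xi:=\frac{\tau_\xi}{\tau_i\,\tau^{[N]}}=Y^cf(B).
\]
Divide Proposition \ref{poisson} for the pair $(T_i,N)$ by $\tau_i\tau^{[N]}$. Using \eqref{Dtau}, we get
\begin{equation}\label{step}
\big(D_i-\kappa_i(N)\big)f(N)=\int_{\PP\Ext^1_U(T_i,N)}g_\xi\,de .
\end{equation}
This proves the lemma for $d=0$. We proceed by induction on $d$.

Let $\xi\neq0$, and let $\ell\ge1$ be the rank of the connecting map $\End(T_i)\to\Ext^1_U(T_i,N)$. By \eqref{rigid}, $\dim\Ext^1_U(T_i,B)=d-\ell$. Let $(E,F)$ be the pieces of $B$. Apply $\Hom(T_i,-)$ to $0\to F\to B\to E\to0$, once on $X$ and once on $U$. On $U$, the image of $\Hom_U(T_i,B)$ in $\Hom_U(T_i,T_i)$ has codimension $\ell$. Comparing the two long exact sequences therefore gives
\[
\kappa(T_i,B)=\kappa(T_i,F)+\kappa(T_i,E)+\ell .
\]
By \eqref{kappa} and \eqref{rigid}, this says that $\kappa_i(B)+\chi(T_i,c)=\kappa_i(N)+\ell$.

By the induction hypothesis for $B$ and by \eqref{eigen}, $g_\xi$ is killed by $\prod_{m=\ell}^{d}(D_i-\kappa_i(N)-m)$. It is therefore killed by the operator $\prod_{m=1}^{d}(D_i-\kappa_i(N)-m)$, which does not depend on $\xi$.

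By Proposition \ref{count}, the supports of the $g_\xi$ lie in one well-ordered set. So this operator acts on each coefficient by a finite linear combination of coefficients, and commutes with the integral. Applying it to \eqref{step} proves the lemma.
\end{proof}

Let $x^{\mu_i}$ be the leading term of $\tau_i$, and put $\varphi_i(\alpha)=\chi(T_i,\alpha)-\chi(\mu_i,\alpha)$. Then
\[
D_ix^\alpha=\varphi_i(\alpha)x^\alpha+\text{higher terms}.
\]
By Lemma \ref{leading}, $Y_k$ has integer coefficients and leading term $x^{\lambda_k}$ for some $\lambda_k$. By \eqref{eigen}, $\varphi_i(\lambda_k)=\delta_{ik}$. As $\sN$ is free of rank $r$, the map $(\varphi_1,\dots,\varphi_r):\sN\to\Z^r$ is an isomorphism.

Let $g\neq0$ be a series with integer coefficients that satisfies the equations of Lemma \ref{ode} for all $i$. Its leading exponent $\alpha$ must satisfy
\[
\kappa_i(N)\le\varphi_i(\alpha)\le\kappa_i(N)+d_i\qquad(1\le i\le r).
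\]
This leaves finitely many possible $\alpha$. The monomial $\prod_iY_i^{\varphi_i(\alpha)}$ has leading term $x^\alpha$ and satisfies the same equations. Subtracting an integer multiple of it from $g$ raises the leading exponent, or gives zero. Starting from $g=f(N)$, this process stops after finitely many steps. Hence
\[
\tau(N)=\tau^{[N]}\sum_{0\le m_i\le d_i}n_{m}\prod_iY_i^{\kappa_i(N)+m_i},\qquad n_m\in\Z .
\]
This is Theorem \ref{laurent}. \qed

\section{$T$-systems with affine boundaries}\label{affsec}

\subsection{The threefold}

Let $\cW=\big((V\setminus0)\times V'\big)/\C^*$ be the resolved conifold, where the coordinates on $V$ have weight $1$ and those on $V'$ have weight $-1$. Let $C=\PP(V)$ be its compact curve, and $\cO(n)$ the sheaf of functions of weight $n$.

The group $G$ acts on $\cW$ through $\bar G=G/(G\cap\{1,\epsilon\})$, and preserves a nowhere vanishing volume form. The bundle $\rho(n)=\rho\otimes\cO(n)$ is $\bar G$-equivariant exactly when $(\rho,n)$ is even.

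By \cite[Theorem 1.2]{BKR}, the $\bar G$-Hilbert scheme $X_0$ of $\cW$ is a projective crepant resolution of $\cW/\bar G$, and its universal family induces an equivalence $D^b(X_0)\simeq D^b_{\bar G}(\cW)$. Let $\Phi$ be the inverse equivalence. If $p_1,p_2$ are the projections of the universal family to $X_0$ and $\cW$, then adjunction gives
\[
\Phi(P)=\big((p_{1*}p_2^*P^\vee)^{\bar G}\big)^\vee
\]
for an equivariant vector bundle $P$. As $p_1$ is finite and flat, $\Phi(P)$ is a vector bundle, of the same rank as $P$. The functor $\Phi$ is linear over $\cW/\bar G$, and commutes with restriction to its open subsets.

The threefold $X_0$ is projective and birational over the quotient of the affine conifold by $\bar G$. We let $X$ be its base change to the complete local ring at the vertex, and put
\[
M_\rho(n)=\Phi(\rho(n)),\qquad \sigma_\rho(n)=\big[\Phi(\rho\otimes\cO_C(n-1))\big]\in\sN,\qquad c_\rho(n)=x^{\sigma_\rho(n)} .
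\]
Up to completion at the vertex, extensions on $X$ are equivariant extensions on $\cW$, and extensions on $U$ are equivariant extensions on $\cW\setminus C$.

\subsection{Proof of Theorem \ref{affine}}

The coordinates on $V$ and on $V'$ give two Koszul sequences. As $V$ and $V'$ are self-dual with trivial determinant, they read
\begin{gather}
0\to\rho(n-1)\to(\rho\otimes V)(n)\to\rho(n+1)\to0,\label{kos1}\\
0\to\rho(n+1)\to(\rho\otimes V')(n)\to\rho(n-1)\to\rho\otimes\cO_C(n-1)\to0.\label{kos2}
\end{gather}

\emph{The recurrence.} We have $\cW\setminus C=\big((V\setminus0)\times(V'\setminus0)\big)/\C^*$. The group $H^1(V\setminus0,\cO)$ lies in degrees $\le-2$, and its part of degree $-2$ is the trivial representation. The same holds for $V'$. By the K\"unneth formula, $H^1(\cW\setminus C,\cO(\pm2))$ is therefore the trivial one-dimensional representation. Schur's lemma gives
\[
\Ext^1_U\big(M_\rho(n\pm1),M_\rho(n\mp1)\big)=\C .
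\]

On $\cW\setminus C$, both \eqref{kos1} and \eqref{kos2} are short exact sequences. Neither splits. Indeed, a splitting would express the identity of $\rho$ through products of a function of weight $1$ and a function of weight $-1$, and all such products vanish at the vertex.

So \eqref{exch} applies to $M_\rho(n+1)$ and $M_\rho(n-1)$. The class $c$ is zero for \eqref{kos1}, which is exact everywhere, and is $\sigma_\rho(n)$ for \eqref{kos2}. Since $\tau$ is multiplicative on direct sums, this is \eqref{tsys}. Restricting \eqref{kos1} to $C$ gives \eqref{coef}.

\emph{Generality.} The bundle $\cO\oplus\cO(1)$ is tilting on $\cW$ \cite{VdB1}. Hence the sum $T$ of the bundles $M_\rho(0)$ and $M_\rho(1)$, over all even pairs, is tilting on $X$. Each summand is indecomposable, since its endomorphism ring is the completion of a nonnegatively graded ring with $\C$ in degree zero. The cohomology of $\cO_C$, $\cO_C(-1)$ and $\cO_C(-2)$ shows that the summands are pairwise non-isomorphic, and that the simple objects dual to $M_\rho(0)$ and $M_\rho(1)$ are
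\[
\Phi(\rho\otimes\cO_C)\qquad\text{and}\qquad\Phi(\rho\otimes\cO_C(-1))[1].
\]
Their classes are $\sigma_\rho(1)$ and $-\sigma_\rho(0)$.

By \eqref{kos1} and \eqref{kos2}, the image of $\sigma_\rho(n)$ in $K_0(X)$ is $\sum_{\rho'}(A_{\rho\rho'}-A'_{\rho\rho'})[M_{\rho'}(n)]$. So $Y_\rho(n)=Y^{\sigma_\rho(n)}$ for $n=0,1$. The series $Y_\rho(1)$ and $Y_\rho(0)^{-1}$ are thus the $Y_k$ of Theorem \ref{seed}, and are algebraically independent.

\emph{Linearity.} Stabilizers act trivially on the fibers of $\cO(|G|)$, so this bundle descends to $\cW/\bar G$. Let $L$ be its pullback to $X$. Then $M_\rho(n+|G|)=M_\rho(n)\otimes L$, and tensoring with $L$ identifies $\Lat_\alpha(M)$ with $\Lat_{\alpha\otimes L}(M\otimes L)$. \qed

\begin{example}
For the trivial group, $X_0=\cW$ has no compact divisor and $c(n)=Qq^n$. The known Donaldson--Thomas series of the resolved conifold gives
\[
T(n)=\prod_{k\ge1}\frac{(1+Qq^{n+k})^k}{(1-q^k)^{2k}} .
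\]
One checks directly that $T(n+1)T(n-1)=(1+Qq^n)\,T(n)^2$, which is \eqref{tsys}.
\end{example}

For any $G$, the variables $T_\rho(n)$ with $\dim\rho=1$ are given by \eqref{rankone}. This includes the extending node of each pair of affine diagrams.

\section{Other boundary conditions}\label{othersec}

\subsection{Toric threefolds}

Let $X_0$ be given by a regular unimodular triangulation of a convex lattice polygon $\Delta$, and complete at the torus-fixed point of the affine cone. Each lattice point $p\in\partial\Delta$ gives a non-compact divisor $D_p$. Cut $\partial\Delta$ along four unit edges that lie on four different sides. This divides the boundary lattice points into consecutive arcs $1,2,3,4$. Let $\mathsf D_a$ be the sum of the $D_p$ over the arc $a$.

\begin{cor}
For every line bundle $L$ there are classes $c,c'$ such that the series \eqref{rankone} satisfy the octahedron relation
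\begin{multline*}
\tau(L)\,\tau\big(L(\mathsf D_1+\mathsf D_3)\big)\\
=x^c\,\tau\big(L(\mathsf D_1)\big)\tau\big(L(\mathsf D_3)\big)+x^{c'}\,\tau\big(L(-\mathsf D_2)\big)\tau\big(L(-\mathsf D_4)\big).
\end{multline*}
\end{cor}

\begin{proof}
On $U$ the sum of the four $\mathsf D_a$ is principal, $\mathsf D_1$ is disjoint from $\mathsf D_3$, and $\mathsf D_2$ is disjoint from $\mathsf D_4$. The two Koszul sequences are therefore extensions between $L$ and $L(\mathsf D_1+\mathsf D_3)$, in opposite directions, with the required middle terms. They do not split, because functions vanishing on some $\mathsf D_a$ lie in $\fm$.

It remains to compute $H^1(U,\cO(\pm(\mathsf D_1+\mathsf D_3)))$. Let $g$ be $\pm1$ on the arcs $1$ and $3$, and $0$ on the other two. By \cite[Theorem 9.1.3]{CLS}, the part of this group of weight $(m,k)\in\Z^2\times\Z$ is the reduced $H^0$ of the subcomplex of $\partial\Delta$ on which $g(p)+\langle m,p\rangle+k<0$.

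Let $m\ne0$. The linear function $\langle m,\cdot\rangle$ is strictly monotone along the two boundary chains joining its top and bottom faces. As $g$ jumps by at most $1$, the sum $g+\langle m,\cdot\rangle$ is weakly monotone along these chains. It has at most one jump on each of the two faces. So all its sublevel sets are connected or empty. For $m=0$, exactly one value of $k$ gives two components. The group is thus one-dimensional, and \eqref{exch} applies.
\end{proof}

For toric $X_0$, the series $\cZ$ counts torus-fixed subschemes. It is the partition function of the topological vertex, up to signs of the variables and a MacMahon factor \cite{MNOP}. The corollary thus gives bilinear equations for its Fourier transform, of the kind conjectured in \cite{BGM1,BGM2}. We have not rewritten them in the gauge theory normalization of \cite{BGM2}.

\subsection{Del Pezzo cones and quotient singularities}

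Tilting bundles exist on the canonical bundle of every del Pezzo surface \cite{VdB2}, and on the $\Gamma$-Hilbert scheme of $\C^3$ for every finite $\Gamma\subset SL_3(\C)$ \cite{BKR}. Theorems \ref{seed} and \ref{laurent} apply to all of them. For a del Pezzo surface the singularity is isolated, so Theorem \ref{laurent} covers every vector bundle, of any rank.

The simplest relation involving higher rank occurs on the canonical bundle of $Z=\PP^2$, where $\cO(-Z)=\cO(3)$. The Euler sequence and its dual give
\[
\tau(\cO(2))\,\tau(\Omega^1_{\PP^2}(2))=\tau(\cO(1))^3+x^{-[\cO_Z(-1)]}\,\tau(\cO)^3 .
\]
Together with \eqref{rankone}, this expresses a rank two count through the rank one series $\cZ$.

\subsection{Remaining questions}\label{limits}

We have counted sheaves by their Euler characteristics. Outside the toric case, the Behrend-weighted Donaldson--Thomas series may differ from $\cZ$, and we have not proved the analogue of Theorem \ref{main} for it. Our solutions are formal series, and we make no claim about their convergence. Finally, the network formulas of \cite{DFK} are manifestly positive. We do not know whether $e(\Lat_\alpha(M))\ge0$ for all the bundles of Theorem \ref{affine} in types $\tilde D$ and $\tilde E$.

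\end{document}
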